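\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\sig}{\sigma}
\newcommand{\Li}{\mathcal L}
\newcommand{\Fi}{\mathcal F}
\newcommand{\Gi}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Potts antiferromagnets down to the tree threshold]{Absence of phase transition in antiferromagnetic Potts models down to the tree threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $q$-state Potts antiferromagnet on $\Z^d$ has a unique Gibbs measure, with exponential decay of correlations, at every temperature including zero, provided that $q\ge(2+\eps)d$ and $d$ is large. This follows from a Poincar\'e inequality, uniform in the volume, boundary condition and temperature, for graphs of large maximum degree $\De$. The inequality holds on all triangle-free graphs when $q\ge(1+\eps)\De$, which is asymptotically optimal, and on arbitrary graphs when $q\ge(1+1/e+\eps)\De$. In particular, the Glauber dynamics for proper $q$-colorings mixes in polynomial time in both ranges.
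\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

This paper concerns the number of colors needed to keep the Potts antiferromagnet disordered at all temperatures. On a graph of maximum degree $\De$, Dobrushin's criterion shows that $q>2\De$ colors are enough; see \cite{SS}. On the $\De$-regular tree, proper $q$-colorings have a unique Gibbs measure when $q\ge\De+1$ and several when $q\le\De$ \cite{BW,Jo}.

Koteck\'y, Sokal and Swart \cite{KSS} proved entropy-driven long-range order for $q=3$ on a class of planar lattices. In their third open problem they asked how the threshold $q_c(\Z^d)$ for such a transition grows with $d$, and they suggested, by comparison with the tree, that $q_c(\Z^d)\approx2d$. The best upper bound known to us is about $3.53\,d$, at zero temperature \cite{GMP}.

We prove the upper bound $q_c(\Z^d)\le(2+o(1))d$. The only feature of $\Z^d$ used in the main estimate is the absence of triangles. For graphs with triangles, the method replaces Dobrushin's constant $2$ by $1+1/e\approx1.368$.

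The argument treats the colors one at a time. A single color class is an independent set. After a suitable conditioning it is exactly a hard-core lattice gas, whose activity at a vertex is the reciprocal of the number of other colors available there. Such a gas is disordered on every graph as long as its activity stays below $e/\De$ \cite{We}. The difficulty is that the colors interact: a vertex that leaves one class enters another. We show that this interaction costs nothing to leading order in $\De$.

\subsection{Statement of the results}

Let $G=(V,E)$ be a finite or infinite simple graph with all degrees at most $\De$, and write $[q]=\{1,\dots,q\}$. Take a finite set $\La\subset V$ with external boundary $\partial\La$, a boundary condition $\xi\in[q]^V$, and $\beta\in[0,\infty]$. The measure $\mu^\xi_{\La,\beta}$ lives on configurations that equal $\xi$ off $\La$, and is given by
\[
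\mu^\xi_{\La,\beta}(\sig)\;\propto\;\exp\big(-\beta\,\#\{\text{monochromatic edges meeting }\La\}\big).
\]
For $\beta=\infty$ it is uniform on the configurations with no such edge; these exist because we always have $q>\De$. Infinite-volume Gibbs measures are defined by the DLR equations. We write $P_u$ and $\Var_u$ for the conditional expectation and variance given all spins except $\sig_u$.

Fix $\eps\in(0,1)$. We consider two hypotheses:
\begin{itemize}
\item[(A)] $q\ge(1+1/e+\eps)\De$;
\item[(B)] $G$ is triangle-free and $q\ge(1+\eps)\De$.
\end{itemize}

\begin{theorem}[\textbf{Uniform Poincar\'e inequality}]\label{T:gap}
There exist $\De_0,K<\infty$, depending only on $\eps$, such that the following holds. If $\De\ge\De_0$ and either {\rm(A)} or {\rm(B)} is satisfied, then for all $\La,\xi$, all $\beta\in[0,\infty]$ and all real functions $f$, we have under $\mu^\xi_{\La,\beta}$
\begin{equation}\label{poincare}
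\Var f\;\le\;K\sum_{u\in\La}\E\,\Var_uf .
\end{equation}
\end{theorem}

We say that $G$ has \emph{subexponential growth} if, around each vertex, the ball of radius $r$ has $e^{o(r)}$ vertices.

\begin{theorem}[\textbf{Strong mixing and uniqueness}]\label{T:mix}
Under the hypotheses of Theorem~\ref{T:gap} there exist $C,c>0$, depending only on $\eps$, such that for every $\beta\in[0,\infty]$:
\begin{itemize}
\item[(a)] If $f$ depends only on the spins in $A\subset\La$, then
\[
\big|\mu^\xi_{\La,\beta}(f)-\mu^{\xi'}_{\La,\beta}(f)\big|\;\le\;C\De\,|A|\,\|f\|_\infty\sum_{y\in\partial\La:\ \xi_y\ne\xi'_y}e^{-c\,\dist(A,y)/\De}.
\]
\item[(b)] If $G$ has subexponential growth, there is exactly one infinite-volume Gibbs measure, and its covariances decay exponentially.
\end{itemize}
\end{theorem}

For the hypercubic lattice, which is triangle-free with $\De=2d$, this gives:

\begin{corollary}[\textbf{The hypercubic lattice}]\label{C:Zd}
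For each $\eps>0$ there is $d_0$ such that, for $d\ge d_0$ and $q\ge(2+\eps)d$, the $q$-state Potts antiferromagnet on $\Z^d$ has a unique Gibbs measure, with exponentially decaying correlations, at every $\beta\in[0,\infty]$.
\end{corollary}

\noindent\textbf{Remarks.}
1. Let $G$ have $n$ vertices and take $\La=V$, $\beta=\infty$. Theorem~\ref{T:gap} says that the discrete-time Glauber dynamics on proper $q$-colorings has relaxation time at most $Kn$. Its mixing time is therefore $O_\eps(n^2\log q)$.

2. The constant $1$ in (B) cannot be lowered. The complete bipartite graph $K_{q,q}$ minus a perfect matching has degree $q-1$. Giving each matched pair its own color yields a proper coloring in which no single spin can be changed, so \eqref{poincare} fails.

3. We do not prove the matching lower bound $q_c(\Z^d)\ge(2-o(1))d$. Also, $\De_0$ is large and we have not computed it, so the theorems add nothing for low-dimensional lattices such as $\Z^2$.

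\subsection{Discussion}

For general graphs, Jerrum \cite{Je} proved rapid mixing of the Glauber dynamics when $q>2\De$, and it is a long-standing conjecture that $q\ge\De+2$ suffices. The constant $2$ was lowered to $11/6$ by Vigoda \cite{Vi}, slightly further in \cite{CDMPP}, and to $1.809$ for large $\De$ by Carlson and Vigoda \cite{CV}. For triangle-free graphs, spatial mixing and rapid mixing were obtained above $1.763\,\De$ in \cite{GMP,CGSV,FGYZ}.

Results near $q=\De$ are known for graphs without short cycles \cite{HV,CLMM} and for line graphs \cite{WZZ}. To our knowledge, all results of the first kind exclude $4$-cycles, and hence exclude $\Z^d$.

In the opposite direction, Peled and Spinka \cite{PS} proved long-range order on $\Z^d$ for $q$ up to a small power of $d$. Frozen colorings give several zero-temperature Gibbs measures for $q\le d+1$ \cite{ABCMS}.

The hard-core picture accounts for both the old constants and the new ones. The number $\ell$ of colors available at a vertex is always at least $q-\De$. On a triangle-free graph it is typically at least about $qe^{-\De/q}$. Requiring the activity $1/\ell$ to be below $1/\De$, which is Dobrushin's condition for the gas, gives $2$ and $1.763$ respectively. Requiring it to be below $e/\De$, which is the true threshold, gives $1+1/e$ and $1$.

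Several ingredients come from earlier work.
\begin{itemize}
\item Lemma~\ref{L:bochner} is an instance of the discrete Bochner identity of Boudou, Caputo, Dai Pra and Posta \cite{BCDP}. We believe that identities of this kind have also been applied recently to colorings of graphs without short cycles.
\item Lemma~\ref{L:hc} is a version, with degree-dependent activities, of the spectral gap theorem of Chen, Feng, Yin and Zhang \cite{CFYZ}. Our proof of it combines Weitz's recursion \cite{We}, a square-root potential as in \cite{SSSY,MP}, spectral independence \cite{ALO}, and the localization method of Chen and Eldan \cite{CE}. That method is used again in Section~\ref{S:pos}.
\item The estimate on the typical size of $\ell$ goes back to Dyer and Frieze \cite{DF}.
\item Deducing spatial mixing from a uniform gap is standard \cite{Ma}.
\end{itemize}
The new step is the transfer of a spectral gap from the hard-core gas to colorings, in Lemmas~\ref{L:center} and~\ref{L:colors}.

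\subsection{Some further open problems}

1) Prove Theorem~\ref{T:gap} for all graphs when $q\ge(1+\eps)\De$. A vertex can have unusually few available colors only if its neighborhood contains many edges, and this should raise the hard-core threshold. Lemma~\ref{L:hc} does not exploit that effect.

2) Extend Theorem~\ref{T:mix}(b) to graphs of exponential growth.

3) Replace $(1+\eps)\De$ in (B) by $\De+O(1)$.

\subsection{Plan of this paper}

Section~\ref{S:main} states six lemmas and derives the theorems from them. Section~\ref{S:zero} contains the core of the argument, which is at zero temperature. Section~\ref{S:pos} passes to positive temperature, and Section~\ref{S:decay} proves decay of correlations. The Appendix proves what we need about the hard-core gas.

\section{Main structure of the proofs}\label{S:main}

Throughout, (A) or (B) holds, and $\De$ is sufficiently large in terms of $\eps$. The letters $C,c$ denote positive constants that depend only on $\eps$ and may change from line to line.

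\subsection{List colorings and their moves}

In a \emph{mixed system}, each edge meeting $\La$ is declared \emph{absent}, \emph{soft} or \emph{hard}. When monochromatic, it then has weight $1$, $e^{-\beta}$ or $0$ respectively. At least $q-\De\ge\eps\De$ colors appear on no neighbor of a given vertex. Hence, in any mixed system,
\begin{equation}\label{marginal}
P_u(\sig_u=a)\;\le\;1/(\eps\De)\qquad(u\in\La,\ a\in[q]).
\end{equation}

A mixed system without soft edges is a \emph{list system}. For a list system, the relation $u\sim v$, the degree $\deg u$ and the neighborhood $\Gamma(u)$ refer to the graph of hard edges inside $\La$. Sums over $u\sim v$ run over \emph{ordered} pairs. Hard boundary edges remove some colors at $u$, leaving a list $L_u$ with
\[
|L_u|\;\ge\;\deg u+q-\De .
\]
The measure is uniform on proper colorings from these lists.

Let $A_u=L_u\setminus\{\sig_v:v\sim u\}$ be the set of available colors, which contains $\sig_u$. Put $\ell_u=|A_u|$, so that $\eps\De\le q-\De\le\ell_u\le q$.

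The move $(u,a)$ is \emph{legal} if $a\in A_u\setminus\{\sig_u\}$; its result is denoted $\sig^{u,a}$. Legal moves connect all colorings. Indeed, we can give the vertices their target colors one by one, each time first recoloring the neighbors that hold the required color.

Two legal moves $(u,a)$ and $(v,b)$ with $u\ne v$ are \emph{compatible} unless $u\sim v$ and $a=b$. Fix a function $f$ and set
\[
\nabla_{u,a}f(\sig)=f(\sig^{u,a})-f(\sig),\qquad
\nabla^2_{u,a;v,b}f(\sig)=\nabla_{v,b}f(\sig^{u,a})-\nabla_{v,b}f(\sig).
\]
The first expression is defined to be $0$ unless the move is legal, and the second to be $0$ unless the moves are compatible. Let $z_u=(\nabla_{u,a}f)_{a\in[q]}\in\mathbb R^q$, and put
\[
D_u=\E|z_u|^2,\quad S_{uv}=\sum_{a,b}\E(\nabla^2_{u,a;v,b}f)^2,\quad D=\sum_uD_u,\quad S=\sum_{u\ne v}S_{uv}.
\]

We use the symmetric generator $\Li f=\sum_{u,a}\nabla_{u,a}f$. With $n_u=f-P_uf$ we have
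\begin{equation}\label{basic}
\sum_a\nabla_{u,a}f=-\ell_un_u,\qquad D_u=2\,\E[\ell_un_u^2],\qquad-\E[f\Li f]=D/2 .
\end{equation}

The \emph{centered gradient} $x$ is defined by
\[
x_{u,a}=\nabla_{u,a}f+n_u=f(\sig^{u,a})-P_uf
\]
if $(u,a)$ is legal, and $x_{u,a}=0$ otherwise. For an array $y=(y_{u,a})$ of random variables we write
\[
\|y\|^2=\sum_{u,a}\E\,y_{u,a}^2,\qquad
Q(y)=\sum_{u,a}\E[\ell_uy_{u,a}^2]+\sum_a\sum_{u\sim v}\E[y_{u,a}y_{v,a}].
\]
Since $\sum_ax_{u,a}^2=\ell_u\Var_uf-n_u^2$ and $|z_u|^2=\ell_u\Var_uf+\ell_un_u^2$, we have
\begin{equation}\label{xfacts}
\sum_ax_{u,a}^2\le|z_u|^2,\qquad
\sum_a\E[\ell_ux_{u,a}^2]\le\E[\ell_u^2n_u^2],\qquad
\frac D4\le\|x\|^2\le\frac D2 .
\end{equation}

\subsection{The basic lemmas}

To obtain a spectral gap of order $\De$ for $\Li$, it suffices to show that $\E(\Li f)^2\ge c\De D$. The left side has an exact expansion.

\begin{lemma}[\textbf{Bochner identity}]\label{L:bochner}
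In every list system,
\[
\E(\Li f)^2=\sum_u\E[\ell_u^2n_u^2]+\sum_a\sum_{u\sim v}\E[\nabla_{u,a}f\,\nabla_{v,a}f]+\frac S4 .
\]
\end{lemma}

Only the middle term can be negative, and it pairs moves to the same color. We may replace the gradient in it by the centered gradient. Errors will be measured in terms of
\[
R=S+\De D,\qquad\eta=\sqrt{(\log\De)/\De}.
\]

\begin{lemma}[\textbf{Centering}]\label{L:center}
In a list system with $q\le4\De$,
\[
\E(\Li f)^2\;\ge\;Q(x)+S/4-C\eta R .
\]
\end{lemma}

The hard-core gas on a finite graph, with activities $\lambda_u>0$, gives an independent set $I$ a probability proportional to $\prod_{u\in I}\lambda_u$. Call $u$ \emph{addable} if neither $u$ nor any neighbor of $u$ is in $I$. Put $\nabla^+_u\phi(I)=\phi(I\cup\{u\})-\phi(I)$ if $u$ is addable, and $0$ otherwise. For distinct nonadjacent $u,v$, the second difference $\nabla^+_u\nabla^+_v\phi$ is then $0$ unless both are addable.

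\begin{lemma}[\textbf{Gap for the hard-core gas}]\label{L:hc}
Let $\theta\in(0,1)$ and $B\ge1$. There is $K_{\rm hc}=K_{\rm hc}(\theta,B)$ with the following property. If all degrees are at most $\De$, and $\lambda_u\deg u\le e\theta^2$ and $\lambda_u\De\le B$ for all $u$, then for every $\phi$,
\begin{equation}\label{hc1}
\Var\phi\;\le\;K_{\rm hc}\sum_u\lambda_u\,\E(\nabla^+_u\phi)^2
\end{equation}
and
\begin{multline}\label{hc2}
\sum_u\Big(1+\frac1{\lambda_u}\Big)\E(\nabla^+_u\phi)^2+\sum_{u\sim v}\E[\nabla^+_u\phi\,\nabla^+_v\phi]
+\sum_{u\ne v,\ u\not\sim v}\E(\nabla^+_u\nabla^+_v\phi)^2\\
\ge\;\frac{\De}{BK_{\rm hc}}\sum_u\E(\nabla^+_u\phi)^2 .
\end{multline}
\end{lemma}

The left side of \eqref{hc2} has the shape of the contribution of one color to $Q(x)+S/4$. Making this precise gives the main estimate.

\begin{lemma}[\textbf{Reduction to single colors}]\label{L:colors}
In a list system with $q\le4\De$,
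\[
Q(x)+S/4\;\ge\;c\De D-C\eta R .
\]
\end{lemma}

The last two lemmas deal with soft edges and with spatial decay.

\begin{lemma}[\textbf{Softening the edges}]\label{L:soft}
Suppose that all list systems satisfy \eqref{poincare} with a constant $K_0=K_0(\eps)$. Then all mixed systems satisfy it with the constant $2K_0$.
\end{lemma}

\begin{lemma}[\textbf{Decay of covariances}]\label{L:cov}
Suppose that a mixed system satisfies \eqref{poincare} with a constant $K=K(\eps)$. If $f$ and $g$ depend on the spins in $A\subset\La$ and $A'\subset\La$ respectively, then
\[
|\Cov(f,g)|\;\le\;C\,(|A|+|A'|)\,\|f\|_\infty\|g\|_\infty\,e^{-c\,\dist(A,A')/\De}.
\]
\end{lemma}

\subsection{Proof of the main theorems, given the basic lemmas}

\begin{proof}[Proof of Theorem~\ref{T:gap}]
By Lemma~\ref{L:soft} it is enough to treat list systems. The middle term in Lemma~\ref{L:bochner} is at least $-\De D$, so
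\begin{equation}\label{crude}
\E(\Li f)^2\;\ge\;\sum_u\E[\ell_u^2n_u^2]-\De D+S/4 .
\end{equation}

Suppose first that $q>4\De$. Then $\ell_u-2\De\ge q/4$, so \eqref{basic} and \eqref{crude} give $\E(\Li f)^2\ge(q/4)(D/2)$.

Suppose next that $q\le4\De$. Lemmas~\ref{L:center} and~\ref{L:colors} give
\[
\E(\Li f)^2\;\ge\;c\De D-C\eta R ,
\]
while \eqref{crude} gives $R\le4\E(\Li f)^2+5\De D$. Since $\eta\to0$ as $\De\to\infty$, we obtain $\E(\Li f)^2\ge c\De D$, with a smaller $c$.

In both cases $\E(\Li f)^2\ge-cq\,\E[f\Li f]$ for all $f$. Taking $f$ to be an eigenfunction shows that every nonzero eigenvalue of $-\Li$ is at least $cq$. Legal moves connect all colorings, so the kernel consists of the constants. Therefore
\[
\Var f\;\le\;\frac1{cq}\sum_u\E[\ell_un_u^2]\;\le\;\frac1c\sum_u\E\Var_uf .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:mix}]
The preceding proof gives \eqref{poincare} for all mixed systems. Let $Y=\{y\in\partial\La:\xi_y\ne\xi'_y\}$, and declare the edges between $\La$ and $Y$ absent. The two boundary conditions then give the same measure on $\La$.

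Now restore these edges one at a time, using the boundary condition $\xi$. Restoring the edge $uy$ reweights the current mixed system by
\[
g=1-(1-e^{-\beta})\one\{\sig_u=\xi_y\}.
\]
By \eqref{marginal}, $\E g\ge1/2$, so the mean of $f$ changes by at most $2|\Cov(f,g)|$. Apply Lemma~\ref{L:cov}, sum over the edges, and do the same for $\xi'$. This proves (a).

For (b), let $\La$ be the $r$-neighborhood of $A$. By subexponential growth, the bound in (a) tends to $0$ as $r\to\infty$, uniformly in $\xi$ and $\xi'$. The DLR equations then give uniqueness. The limit of the finite-volume measures is a Gibbs measure, and it inherits the bound of Lemma~\ref{L:cov}.
\end{proof}

\section{The zero-temperature case}\label{S:zero}

In this section we work in a list system. After the proof of Lemma~\ref{L:bochner}, we assume $q\le4\De$.

\subsection{The Bochner identity and centering}

\begin{proof}[Proof of Lemma~\ref{L:bochner}]
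Expand $(\Li f)^2$ as a sum over ordered pairs of legal moves. Pairs at the same vertex give the first term, by \eqref{basic}. Incompatible pairs at distinct vertices give the second.

A coloring together with two compatible moves spans a square of four proper colorings. Let the values of $f$ on it be $f_{00},f_{10},f_{01},f_{11}$, and put $s=f_{11}-f_{10}-f_{01}+f_{00}$. At each corner, the two moves along the sides are legal and compatible, and their second difference is $\pm s$. The product of the two first differences, summed over the four corners, equals $s^2$. The measure is uniform, so compatible pairs contribute $S/4$.
\end{proof}

We will twice need to know how $z_v$ varies when a neighbor of $v$ is resampled. For a scalar or vector function $z$,
\[
\E\Var_uz=\E\Big[\frac1{2\ell_u}\sum_{a:\,(u,a)\text{ legal}}|z(\sig^{u,a})-z(\sig)|^2\Big].
\]

\begin{lemma}[\textbf{Variation of the gradient}]\label{L:var}
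If $u\sim v$, then $\E\Var_uz_v\le C(S_{uv}+D_v)/\De$.
\end{lemma}

\begin{proof}
Let $(u,a)$ be legal and let $\sig'=\sig^{u,a}$. The legal moves at $v$ are the same in $\sig$ and $\sig'$, except possibly for two colors: $a$, which is illegal in $\sig'$, and $\sig_u$, which is illegal in $\sig$. Hence
\[
|z_v(\sig')-z_v(\sig)|^2=\sum_b\big(\nabla^2_{u,a;v,b}f(\sig)\big)^2+\big(\nabla_{v,a}f(\sig)\big)^2+\big(\nabla_{v,\sig_u}f(\sig')\big)^2 .
\]
Sum over $a$ and take expectations. The first term gives $S_{uv}$, and the second gives at most $D_v$. The third gives the same as the second, because $(\sig,a)\mapsto(\sig',\sig_u)$ is an involution. Finally use $\ell_u\ge\eps\De$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:center}]
By Lemma~\ref{L:bochner} and \eqref{xfacts}, it suffices to bound the absolute value of
\[
J=\sum_a\sum_{u\sim v}\E[x_{u,a}x_{v,a}-\nabla_{u,a}f\,\nabla_{v,a}f].
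\]
For $u\sim v$, the colors that are legal at both vertices form the set $A_u\cap A_v$. Using the symmetry between $u$ and $v$, we get $J=\sum_{u\sim v}\E[n_uB_{uv}]$, where
\[
B_{uv}=\sum_{a\in A_u\cap A_v}(2\nabla_{v,a}f+n_v)=\sum_a\big(2\cdot\one\{a\in A_u\}-r_{uv}\big)\nabla_{v,a}f
\]
and $r_{uv}=|A_u\cap A_v|/\ell_v$.

A move $\sig\to\sig'$ at $u$ leaves $A_u$ and $A_v\setminus A_u$ unchanged, and changes $\ell_v$ by at most $1$. So it changes $r_{uv}$ by at most $1/(\eps\De)$, and
\[
|B_{uv}(\sig')-B_{uv}(\sig)|\;\le\;2\sqrt q\,|z_v(\sig')-z_v(\sig)|+\frac{\sqrt q}{\eps\De}\,|z_v(\sig)| .
\]
Lemma~\ref{L:var} now gives $\E\Var_uB_{uv}\le C(S_{uv}+D_v)$.

We have $P_un_u=0$ and $\E n_u^2\le CD_u/\De$. Two applications of the Cauchy--Schwarz inequality yield
\[
|J|\;\le\;C\sum_{u\sim v}\sqrt{D_u/\De}\,\sqrt{S_{uv}+D_v}\;\le\;C\sqrt{DR}\;\le\;CR/\sqrt\De .\qedhere
\]
\end{proof}

\subsection{Rarity of vertices with few available colors}

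Call a vertex $u$ \emph{good} in a coloring if
\begin{equation}\label{good}
\ell_u-1\;\ge\;\frac{\deg u+\eps\De/2}{e},
\end{equation}
and \emph{bad} otherwise. The next lemma says that bad vertices carry a negligible part of the gradient, whatever the function $f$. It is the only place where triangles matter.

\begin{lemma}[\textbf{Contribution of bad vertices}]\label{L:bad}
We have
\[
\sum_u\E\big[\one\{u\text{ bad}\}\,|z_u|^2\big]\;\le\;C\eta^2R/\De .
\]
\end{lemma}

\begin{proof}
Under (A) we have $\ell_u\ge(1/e+\eps)\De$, so no vertex is bad. Assume (B). Fix $u$, and condition on all spins outside $\Gamma(u)$, including $\sig_u$. Write $\E'$ for the conditional expectation. There are no edges inside $\Gamma(u)$, so the spins $\sig_w$, $w\sim u$, are now independent and uniform on the sets $A_w$.

The arithmetic--geometric mean inequality gives
\[
\E'\ell_u=\sum_{a\in L_u}\prod_{w\sim u}\Big(1-\frac{\one\{a\in A_w\}}{\ell_w}\Big)
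\;\ge\;|L_u|\prod_{w\sim u}\Big(1-\frac1{\ell_w}\Big)^{\ell_w/|L_u|}.
\]
Here $(1-1/\ell_w)^{\ell_w}\ge\exp(-1-1/(\eps\De-1))$. Moreover, for large $\De$,
\[
\Big(1+\frac1{\eps\De-1}\Big)\deg u\;\le\;\deg u+\eps\De\;\le\;|L_u| .
\]
Thus $\E'\ell_u\ge(\deg u+\eps\De)/e$. If $u$ is bad, then $\ell_u$ lies at least $\eps\De/6$ below this mean. Each neighbor affects $\ell_u$ by at most $1$. By the bounded differences inequality, the conditional probability that $u$ is bad is at most $e^{-s}$, where $s=\eps^2\De/18$.

Let $g=|z_u|$, and let $\Ent'$ denote entropy under $\E'$. We use the entropy inequality
\[
\E'[g^2F]\;\le\;\Ent'(g^2)+\E'[g^2]\,\log\E'e^F
\]
with $F=s\one\{u\text{ bad}\}$, for which $\E'e^F\le2$.

The uniform measure on $m\ge3$ points satisfies $\Ent(g^2)\le\frac{\log(m-1)}{1-2/m}\Var g$ \cite[Theorem~A.1]{DS}. Entropy tensorizes over independent spins, and $\Var_wg\le\Var_wz_u$. Therefore
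\[
\Ent'(g^2)\;\le\;C\log\De\sum_{w\sim u}\E'\Var_wz_u .
\]
Averaging over the conditioning and using Lemma~\ref{L:var}, we find
\[
\E\big[\one\{u\text{ bad}\}|z_u|^2\big]\;\le\;\frac C\De\Big(\frac{\log\De}\De\sum_{w\sim u}(S_{wu}+D_u)+D_u\Big).
\]
Summing over $u$ gives the bound $C(\log\De)R/\De^2$, as claimed.
\end{proof}

\subsection{A color class as a hard-core gas}

Fix a color $a$. Given the random coloring $\sig$, let $I=\{u:\sig_u=a\}$. Form a second coloring $\tau$ by giving each $u\in I$, independently, a uniformly chosen color from $A_u(\sig)\setminus\{a\}$, and leaving the other vertices unchanged. Since $I$ is an independent set, $\tau$ is a proper list coloring. It does not use $a$. The pair $(\tau,I)$ determines $\sig$.

If no neighbor of $u$ has color $a$ in $\sig$, then $\sig$ and $\tau$ agree on $\Gamma(u)$, and so
\begin{equation}\label{sameell}
\ell_u(\sig)=\ell_u(\tau).
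\end{equation}
This applies when $u\in I$, and also when $(u,a)$ is legal in $\sig$.

\begin{lemma}[\textbf{Hard-core representation}]\label{L:rep}
Given $\tau$, the set $I$ is a hard-core gas on $\{u:a\in L_u\}$ with activities $\lambda_u=1/(\ell_u(\tau)-1)$.
\end{lemma}

\begin{proof}
Take any proper list coloring $\tau$ that avoids $a$, and any independent subset $I$ of $\{u:a\in L_u\}$. Painting $I$ with $a$ gives a proper list coloring $\sig$, from which $\tau$ can be produced. Since $\sig$ is uniform, the probability of $(\tau,I)$ is proportional to $\prod_{u\in I}(\ell_u(\sig)-1)^{-1}$. Now use \eqref{sameell}.
\end{proof}

Let $\Fi_a$ be the $\sigma$-field generated by $\tau$ and by the part of $I$ on vertices that are bad in $\tau$. Let $U$ be the set of vertices that are good in $\tau$, have $a$ in their list, and have no neighbor in that part of $I$. Given $\Fi_a$, the set $I\cap U$ is a hard-core gas on $U$.

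By \eqref{good}, this gas satisfies the hypotheses of Lemma~\ref{L:hc} with
\[
\theta^2=\frac1{1+\eps/2},\qquad B=\frac{2e}\eps .
\]
So does the gas on any subset of $U$. By \eqref{sameell}, a vertex $u$ is an addable vertex of $U$ exactly when
\[
\chi_{u,a}:=\one\{(u,a)\text{ is legal in }\sig\text{ and }u\text{ is good in }\sig\}
\]
equals $1$. In that case $1+1/\lambda_u=\ell_u(\sig)$, and adding $u$ to $I$ is the move $(u,a)$.

\subsection{Reduction to single colors}

Applying \eqref{hc2} to $f$ itself would produce the gradient $\nabla_{u,a}f$, whereas we need the centered gradient $x_{u,a}$. Their difference $n_u$ depends very little on any one color class. We can therefore supply it by adding to $f$ a linear function of $I$.

\begin{proof}[Proof of Lemma~\ref{L:colors}]
\emph{Step 1: the hard-core inequality.}
Fix $a$. For $u\in U$ define
\[
\bar n_{u,a}=\E[\,n_u\mid\Fi_a,\ \chi_{u,a}=1\,],
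\]
and put $\bar n_{u,a}=0$ for $u\notin U$. Given $\Fi_a$ these numbers are constants, and
\[
\phi=f(\sig)+\sum_{u\in I\cap U}\bar n_{u,a}
\]
is a function of $I\cap U$. Its gradient is
\[
y_{u,a}:=\nabla^+_u\phi=\chi_{u,a}(\nabla_{u,a}f+\bar n_{u,a}).
\]
Its second differences, at nonadjacent addable vertices $u$ and $v$, are $\nabla^2_{u,a;v,a}f$.

Apply \eqref{hc2} conditionally on $\Fi_a$, take expectations, and sum over $a$. This gives
\begin{equation}\label{step1}
Q(y)+S_=\;\ge\;c\De\|y\|^2,\qquad\text{where}\quad S_==\sum_a\sum_{u\ne v,\ u\not\sim v}\E(\nabla^2_{u,a;v,a}f)^2 .
\end{equation}

\emph{Step 2: second differences of a single color.}
We claim that
\begin{equation}\label{step2}
S_=\;\le\;\Big(1+\frac3{\eps\De}\Big)\frac S4 .
\end{equation}
Fix distinct nonadjacent $u,v$, and condition on all other spins. Then $(\sig_u,\sig_v)$ is uniform on $A_u\times A_v$. Subtract from $f$ a function of $\sig_u$ and a function of $\sig_v$, so as to obtain a matrix $F$ on $A_u\times A_v$ with zero row and column sums. Write $|F|^2$ for the sum of its squared entries.

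For $(a,b)\in A_u\times A_v$,
\[
\nabla^2_{u,a;v,b}f=F(a,b)-F(a,\sig_v)-F(\sig_u,b)+F(\sig_u,\sig_v).
\]
The four terms are orthogonal. The conditional mean square is therefore
\[
F(a,b)^2+\frac1{\ell_v}\sum_{b'}F(a,b')^2+\frac1{\ell_u}\sum_{a'}F(a',b)^2+\frac{|F|^2}{\ell_u\ell_v}.
\]
Its sum over all $(a,b)$ is $4|F|^2$. Its sum over the pairs with $a=b$ is at most $(1+3/(\eps\De))|F|^2$. This proves \eqref{step2}.

\emph{Step 3: $y$ is close to $x$.}
We have
\[
y_{u,a}-x_{u,a}=\chi_{u,a}(\bar n_{u,a}-n_u)-\one\{u\text{ bad in }\sig\}\,x_{u,a}.
\]
By \eqref{xfacts} and Lemma~\ref{L:bad}, the second term has squared norm at most $C\eta^2R/\De$.

For the first term, condition on $\Fi_a$ and on $\chi_{u,a}=1$. Then $I\cap U$ is a hard-core gas on $U\setminus(\Gamma(u)\cup\{u\})$, and $\bar n_{u,a}$ is the mean of $n_u$. Adding a vertex $w$ to this gas does not change $A_u$. By \eqref{basic}, it therefore changes $n_u$ by
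\[
-\frac1{\ell_u}\sum_b\nabla^2_{w,a;u,b}f .
\]
The square of this quantity is at most $\ell_u^{-1}\sum_b(\nabla^2_{w,a;u,b}f)^2$. Since $\lambda_w\le B/\De$, inequality \eqref{hc1} gives
\[
\E\big[\chi_{u,a}(\bar n_{u,a}-n_u)^2\big]\;\le\;\frac C{\De^2}\sum_{w\ne u}\sum_b\E(\nabla^2_{w,a;u,b}f)^2 .
\]
The sum of the right side over $u$ and $a$ is $CS/\De^2$. Altogether,
\begin{equation}\label{step3}
\|y-x\|^2\;\le\;C\eta^2R/\De .
\end{equation}

\emph{Step 4: conclusion.}
The bilinear form associated with $Q$ has norm at most $q+\De\le5\De$, and $\|x\|^2\le R/\De$. So \eqref{step3} implies
\[
|Q(y)-Q(x)|+\De\,\big|\,\|y\|^2-\|x\|^2\big|\;\le\;C\eta R .
\]
Insert this and \eqref{step2} into \eqref{step1}, and use $\|x\|^2\ge D/4$.
\end{proof}

\section{The positive-temperature case}\label{S:pos}

We represent a soft edge as an edge that becomes hard at a random time. Watching this happen reveals very little about the spins.

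\begin{proof}[Proof of Lemma~\ref{L:soft}]
Fix $G,\La,\xi$ and $q$. For $\beta<\infty$, let $K(\beta)$ be the best constant in \eqref{poincare}, maximized over the finitely many ways of declaring the edges absent, soft or hard. This is a finite, continuous function of $\beta$. When $\beta=\infty$, soft edges are hard and there is nothing to prove.

Let $\delta_e$ be the indicator that the edge $e$ is monochromatic. Put
\[
\omega(s)=\frac1{\eps\De}\max_{1\le m\le\De}me^{-sm}.
\]
Splitting the range of integration at $1/\De$ and at $1$ gives
\begin{equation}\label{omega}
\int_0^\infty\omega(s)\,ds\;\le\;\frac{2+\log\De}{\eps\De}.
\end{equation}

Consider a mixed system at inverse temperature $s$, and a function $F=\sum_{e\text{ soft}}\alpha_e\delta_e$. Suppose that $m\ge1$ soft edges join $u$ to vertices of color $a$. Then $P_u(\sig_u=a)\le e^{-sm}/(\eps\De)$. By the Cauchy--Schwarz inequality, the square of the sum of $\alpha_e$ over these edges is at most $m$ times the sum of the $\alpha_e^2$. Hence
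\[
\Var_uF\le\omega(s)\sum_{e\ni u}\alpha_e^2,\qquad\text{and so}\qquad\Var F\le2\omega(s)K(s)\sum_e\alpha_e^2 .
\]
Taking $\alpha_e=\Cov(f,\delta_e)$ and using $\Cov(f,F)^2\le\Var f\,\Var F$, we get
\begin{equation}\label{edges}
\sum_{e\text{ soft}}\Cov(f,\delta_e)^2\;\le\;2\omega(s)K(s)\Var f .
\end{equation}

Now take a mixed system at inverse temperature $\beta$. Given $\sig$, attach independent times $T_e$ to the soft edges. The time $T_e$ is exponential with mean $1$ if $\delta_e=0$, and is infinite if $\delta_e=1$. For $0\le t\le\beta$, let $\Gi_t$ record those times that are at most $t$.

By Bayes' formula, the law of $\sig$ given $\Gi_t$ is a mixed system. In it, the edges with $T_e\le t$ are hard, and the remaining soft edges have inverse temperature $\beta-t$. Write $\E_t,\Cov_t,\Var_t$ for this law.

A remaining soft edge $e$ becomes hard at rate $1-\E_t\delta_e$, which is at least $1/2$ by \eqref{marginal}. When it does, the martingale $\E_tf$ jumps by $-\Cov_t(f,\delta_e)/(1-\E_t\delta_e)$. By \eqref{edges},
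\[
-\frac d{dt}\,\E\Var_tf=\E\sum_e\frac{\Cov_t(f,\delta_e)^2}{1-\E_t\delta_e}\;\le\;4\,\omega(\beta-t)K(\beta-t)\,\E\Var_tf .
\]

At time $t=\beta$ the conditional law is a list system. Extra conditioning can only decrease an expected conditional variance, so
\[
\E\Var(f\mid\Gi_\beta)\;\le\;K_0\sum_u\E\Var\big(f\mid\Gi_\beta,(\sig_v)_{v\ne u}\big)\;\le\;K_0\sum_u\E\Var_uf .
\]
Combining the last two displays gives
\[
K(\beta)\;\le\;M(\beta):=K_0\exp\Big(4\int_0^\beta\omega(s)K(s)\,ds\Big).
\]
Thus $M'\le4\omega M^2$, and so $1/M(\beta)\ge1/K_0-4\int_0^\infty\omega$. By \eqref{omega}, this is at least $1/(2K_0)$ when $\De$ is large.
\end{proof}

\section{Decay of correlations}\label{S:decay}

\begin{proof}[Proof of Lemma~\ref{L:cov}]
Normalize $\|f\|_\infty=\|g\|_\infty=1$. We may assume that $r=\dist(A,A')\ge3$. Put $k=\lfloor(r-1)/2\rfloor$ and $t=k/(e^2\De)$.

Run the stationary heat-bath dynamics $(\sig(s))_{s\ge0}$, with generator $\sum_u(P_u-1)$. Construct it from independent rate-one Poisson clocks at the vertices, with an independent uniform variable attached to each ring. By \eqref{poincare} its spectral gap is at least $1/K$. Hence
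\[
\big|\Cov\big(\E[f(\sig(t))\mid\sig(0)],\ \E[g(\sig(t))\mid\sig(0)]\big)\big|\;\le\;e^{-2t/K}.
\]

Let $\tilde f$ be the value that $f(\sig(t))$ takes when all clocks at distance more than $k$ from $A$ are switched off. Define $\tilde g$ likewise from $A'$. Given $\sig(0)$, these two variables are independent.

If $\tilde f\ne f(\sig(t))$, then some path of $k$ vertices starting in $A$ has clocks that ring at decreasing times in $(0,t]$. This has probability at most
\[
|A|\,\De^kt^k/k!\;\le\;|A|\,e^{-k}.
\]
The analogous bound holds for $g$. So the conditional covariance of $f(\sig(t))$ and $g(\sig(t))$ given $\sig(0)$ is at most $C(|A|+|A'|)e^{-k}$ in absolute value. The lemma follows by adding the two contributions to $\Cov(f,g)$.
\end{proof}

\appendix
\section{Some facts about the hard-core gas}

This appendix proves Lemma~\ref{L:hc}. For a vertex set $F$, let $\nu_F$ be the gas on the subgraph induced by $F$, and let $I_u=\one\{u\in I\}$. The hypotheses of the lemma are preserved when vertices are deleted or activities are decreased.

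\subsection{A Bochner identity}

Let $\Li=\sum_u\Li_u$, where $\Li_u$ adds $u$ at rate $b_u$ when it is addable, and removes it at rate $r_u$. Suppose that $b_u/r_u=\lambda_u$. This generator is reversible and irreducible, and its Dirichlet form is $\sum_ub_u\E(\nabla^+_u\phi)^2$. We have
\begin{multline}\label{hcbochner}
\E(\Li\phi)^2=\sum_ub_u(b_u+r_u)\,\E(\nabla^+_u\phi)^2+\sum_{u\sim v}b_ub_v\,\E[\nabla^+_u\phi\,\nabla^+_v\phi]\\
+\sum_{u\ne v,\ u\not\sim v}b_ub_v\,\E(\nabla^+_u\nabla^+_v\phi)^2 .
\end{multline}
To see this, compute $\E[\Li_u\phi\,\Li_v\phi]$ conditionally on the state of all other vertices. For $u=v$ it is a calculation for a two-state chain. For $u\sim v$ the product vanishes unless both vertices are addable. For distinct nonadjacent vertices it is a calculation for a product of two two-state chains.

\subsection{Bounded influence}

For $W\subset F$, set
\[
m(F,W)=-\log\nu_F(I\cap W=\varnothing),\qquad T(F,W)=\sum_w\big|\nu_F(I_w)-\nu_{F\setminus W}(I_w)\big| .
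\]

\begin{lemma}[\textbf{Effect of emptying a set}]\label{L:empty}
With $H=\sqrt{B/\De}\,/(1-\theta)$, we have
\[
T(F,W)\;\le\;H\sqrt{|W|\,m(F,W)} .
\]
\end{lemma}

\begin{proof}
We use induction on $|F|$. Write $W=\{u_1,\dots,u_s\}$ and $F_i=F\setminus\{u_1,\dots,u_{i-1}\}$. Let $W_i$ be the set of neighbors of $u_i$ in $F_{i+1}$. Put $p_i=\nu_{F_i}(I_{u_i})$ and $m_i=m(F_{i+1},W_i)$.

Under $\nu_{F_i}$, with probability $1-p_i$ the configuration is a sample from $\nu_{F_{i+1}}$. With probability $p_i$ it consists of $u_i$ together with a sample from $\nu_{F_{i+1}\setminus W_i}$. Telescoping, and using the induction hypothesis, we get
\[
T(F,W)\;\le\;\sum_ip_i\big(1+T(F_{i+1},W_i)\big)\;\le\;\sum_ip_i\big(1+H\sqrt{|W_i|\,m_i}\big).
\]

We have $p_i/(1-p_i)=\lambda_{u_i}e^{-m_i}$ and $m_ie^{-m_i}\le1/e$. Therefore
\[
p_i\le B/\De,\qquad p_i\,|W_i|\,m_i\le\lambda_{u_i}(\deg u_i)/e\le\theta^2 .
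\]
Also $\sum_ip_i\le-\sum_i\log(1-p_i)=m(F,W)$. The Cauchy--Schwarz inequality now gives
\[
T(F,W)\;\le\;\sqrt{m(F,W)}\,\Big(\sqrt{sB/\De}+H\theta\sqrt s\Big)=H\sqrt{s\,m(F,W)} .\qedhere
\]
\end{proof}

Since $m(F,W)\le|W|B/\De$, the lemma gives $T(F,W)\le B/(1-\theta)$ whenever $|W|\le\De$. Apply this to the neighbors of $u$ in $F\setminus\{u\}$. With $p_u=\nu_F(I_u)$ and $\kappa=1+B/(1-\theta)$, we obtain
\[
\sum_w|\Cov(I_u,I_w)|\;\le\;\kappa\,p_u .
\]
Hence $\Var(\sum_u\alpha_uI_u)\le\kappa\sum_up_u\alpha_u^2$ for all real $\alpha_u$. Taking $\alpha_u=\Cov(\phi,I_u)/p_u$ and using the Cauchy--Schwarz inequality, we conclude that
\begin{equation}\label{si}
\sum_u\frac{\Cov(\phi,I_u)^2}{p_u}\;\le\;\kappa\Var\phi .
\end{equation}

\subsection{The spectral gap}

\begin{proof}[Proof of Lemma~\ref{L:hc}]
Give the points of $I$ independent uniform labels in $[0,1]$, and let $I^t$ be the set of points with label above $t$. Given $I^t$, the set $I\setminus I^t$ is a hard-core gas with activities $t\lambda_u$, on the vertices that are neither in nor adjacent to $I^t$. Let $p_u^t$ and $\Cov^t$ denote its occupation probabilities and covariances.

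As $t$ decreases, the vertex $u$ joins $I^t$ at rate $p_u^t/t$. When it does, the martingale $\E[\phi\mid I^t]$ jumps by $\Cov^t(\phi,I_u)/p_u^t$. So $v(t)=\E\Var(\phi\mid I^t)$ satisfies, by \eqref{si},
\[
v'(t)=\frac1t\,\E\sum_u\frac{\Cov^t(\phi,I_u)^2}{p_u^t}\;\le\;\frac\kappa t\,v(t).
\]
It follows that $\Var\phi=v(1)\le t^{-\kappa}v(t)$.

Choose $t=1/(2B)$. Apply \eqref{hcbochner} to the conditional gas, with $b_u=t\lambda_u\le1/(2\De)$ and $r_u=1$. The first term is at least the Dirichlet form. The second is at least $-\frac12$ times the Dirichlet form, and the third is nonnegative. So the conditional gas has spectral gap at least $1/2$. Averaging over $I^t$ gives
\[
v(t)\;\le\;2t\sum_u\lambda_u\,\E(\nabla^+_u\phi)^2 .
\]
This proves \eqref{hc1} with $K_{\rm hc}=2(2B)^{\kappa-1}$.

Finally, take $b_u=1$ and $r_u=1/\lambda_u$. By \eqref{hc1} and $\lambda_u\le B/\De$, this generator has spectral gap at least $\De/(BK_{\rm hc})$. Hence $\E(\Li\phi)^2$ is at least $\De/(BK_{\rm hc})$ times the Dirichlet form. In view of \eqref{hcbochner}, this is \eqref{hc2}.
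\end{proof}

\begin{thebibliography}{99}

\bibitem{ABCMS} N.~Alon, R.~Brice\~no, N.~Chandgotia, A.~Magazinov and Y.~Spinka, Mixing properties of colourings of the $\Z^d$ lattice, \emph{Combin. Probab. Comput.} 30 (2021).

\bibitem{ALO} N.~Anari, K.~Liu and S.~Oveis Gharan, Spectral independence in high-dimensional expanders and applications to the hardcore model, FOCS 2020.

\bibitem{BCDP} A.-S.~Boudou, P.~Caputo, P.~Dai Pra and G.~Posta, Spectral gap estimates for interacting particle systems via a Bochner-type identity, \emph{J. Funct. Anal.} 232 (2006).

\bibitem{BW} G.~Brightwell and P.~Winkler, Random colorings of a Cayley tree, in \emph{Contemporary Combinatorics}, Bolyai Soc. Math. Stud. 10 (2002).

\bibitem{CV} C.~Carlson and E.~Vigoda, Flip dynamics for sampling colorings: improving $(11/6-\eps)$ using a simple metric, SODA 2025.

\bibitem{CDMPP} S.~Chen, M.~Delcourt, A.~Moitra, G.~Perarnau and L.~Postle, Improved bounds for randomly sampling colorings via linear programming, SODA 2019.

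\bibitem{CFYZ} X.~Chen, W.~Feng, Y.~Yin and X.~Zhang, Rapid mixing of Glauber dynamics via spectral independence for all degrees, FOCS 2021.

\bibitem{CE} Y.~Chen and R.~Eldan, Localization schemes: a framework for proving mixing bounds for Markov chains, FOCS 2022.

\bibitem{CGSV} Z.~Chen, A.~Galanis, D.~\v Stefankovi\v c and E.~Vigoda, Rapid mixing for colorings via spectral independence, SODA 2021.

\bibitem{CLMM} Z.~Chen, K.~Liu, N.~Mani and A.~Moitra, Strong spatial mixing for colorings on trees and its algorithmic applications, FOCS 2023.

\bibitem{DS} P.~Diaconis and L.~Saloff-Coste, Logarithmic Sobolev inequalities for finite Markov chains, \emph{Ann. Appl. Probab.} 6 (1996).

\bibitem{DF} M.~Dyer and A.~Frieze, Randomly coloring graphs with lower bounds on girth and maximum degree, \emph{Random Structures Algorithms} 23 (2003).

\bibitem{FGYZ} W.~Feng, H.~Guo, Y.~Yin and C.~Zhang, Rapid mixing from spectral independence beyond the Boolean domain, SODA 2021.

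\bibitem{GMP} L.~A.~Goldberg, R.~Martin and M.~Paterson, Strong spatial mixing with fewer colors for lattice graphs, \emph{SIAM J. Comput.} 35 (2005).

\bibitem{HV} T.~P.~Hayes and E.~Vigoda, A non-Markovian coupling for randomly sampling colorings, FOCS 2003.

\bibitem{Je} M.~Jerrum, A very simple algorithm for estimating the number of $k$-colorings of a low-degree graph, \emph{Random Structures Algorithms} 7 (1995).

\bibitem{Jo} J.~Jonasson, Uniqueness of uniform random colorings of regular trees, \emph{Statist. Probab. Lett.} 57 (2002).

\bibitem{KSS} R.~Koteck\'y, A.~D.~Sokal and J.~M.~Swart, Entropy-driven phase transition in low-temperature antiferromagnetic Potts models, \emph{Comm. Math. Phys.} 330 (2014); arXiv:1205.4472.

\bibitem{Ma} F.~Martinelli, Lectures on Glauber dynamics for discrete spin models, Lecture Notes in Math. 1717, Springer (1999).

\bibitem{MP} M.~Michelen and W.~Perkins, Analyticity for classical gasses via recursion, \emph{Comm. Math. Phys.} 399 (2023).

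\bibitem{PS} R.~Peled and Y.~Spinka, Rigidity of proper colorings of $\Z^d$, \emph{Invent. Math.} 232 (2023); arXiv:1808.03597.

\bibitem{SS} J.~Salas and A.~D.~Sokal, Absence of phase transition for antiferromagnetic Potts models via the Dobrushin uniqueness theorem, \emph{J. Stat. Phys.} 86 (1997).

\bibitem{SSSY} A.~Sinclair, P.~Srivastava, D.~\v Stefankovi\v c and Y.~Yin, Spatial mixing and the connective constant: optimal bounds, \emph{Probab. Theory Related Fields} 168 (2017).

\bibitem{Vi} E.~Vigoda, Improved bounds for sampling colorings, \emph{J. Math. Phys.} 41 (2000).

\bibitem{WZZ} Y.~Wang, C.~Zhang and Z.~Zhang, Sampling proper colorings on line graphs using $(1+o(1))\De$ colors, STOC 2024.

\bibitem{We} D.~Weitz, Counting independent sets up to the tree threshold, STOC 2006.

\end{thebibliography}

\end{document}
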